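# The zeroth law of turbulence for a force that does not depend on the viscosity

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove anomalous dissipation for the three-dimensional Navier–Stokes equations driven by one fixed body force. First, we construct a continuous, time-periodic force for which, along a sequence $\nu_j\to0$, there are time-periodic solutions with bounded energy and mean dissipation rate bounded away from zero. Second, we construct a smooth initial datum and a force in $C^\infty_tC^\alpha_x$, for all $\alpha<1$, such that for every sufficiently small viscosity nearly all the initial energy is dissipated in unit time. A variant of the second force gives Richardson's $t^3$ law, with upper and lower bounds, for horizontal backward pair dispersion.

## 1. Introduction

Consider, on $\mathbb T^3=\mathbb R^3/\mathbb Z^3$,
$$\partial_tu+u\cdot\nabla u+\nabla p=\nu\Delta u+F,\qquad \operatorname{div}u=0. \tag{NS}$$
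The zeroth law of turbulence asserts that if the forcing is held fixed and $\nu\to0$, then the energy stays bounded while the mean dissipation rate $\epsilon=\nu\langle|\nabla u|^2\rangle$ stays bounded away from zero. Richardson's law asserts that the mean square separation of two particles grows like $t^3$.

### Previous results

For a given force, the known estimates are upper bounds. Constantin [8] used a diffusive back-to-labels map to prove
$$\langle\delta_t^2\rangle\le3\delta_0^2+24E_0t^2+6\epsilon_Bt^3,$$
where $\epsilon_B=O(1/\nu)$ bounds the long-time mean dissipation. Doering and Foias [11] proved $\epsilon\lesssim U^3/L+\nu U^2/L^2$, where $U$ is the root mean square velocity and $L$ is the forcing scale.

Anomalous dissipation is known for passive scalars in prescribed flows [1, 6, 12, 14], and Richardson dispersion has been obtained in kinematic models [23, 24].

For (NS), following work of Jeong and Yoneda [18], Bruè and De Lellis [4] proved anomalous dissipation in finite time with a family of forces $F^\nu$ bounded in $C^0_tC^\alpha_x$. Later work reached Onsager-critical regularity [3, 20] and time-independent forces [19]. Cheskidov [5] treated long-time averages. See [21, 22] for recent variants.

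In these Navier–Stokes constructions **the force changes with the viscosity**. One prescribes a stirring flow and includes its viscous term in the force. The problem of removing this dependence goes back to [4]. To my knowledge it has remained open, both in finite time and for long-time averages. We solve it in both settings.

### Results

Throughout, $\|\cdot\|$ denotes the spatial $L^2$ norm or the corresponding operator norm.

**Theorem 1 (long-time averages).** There exist a continuous, divergence-free, mean-zero force $F$ on $\mathbb T^3\times\mathbb R$, $1$-periodic in time, and a sequence $\nu_j\to0$ with the following property. Equation (NS), with viscosity $\nu_j$ and force $F$, has a mean-zero, $1$-periodic strong solution $u_j$, and
$$\sup_{j,t}\|u_j(t)\|<\infty,\qquad \liminf_{j\to\infty}\ \nu_j\int_0^1\|\nabla u_j\|^2dt\ge\frac16 .$$

By periodicity, $\epsilon_j=\nu_j\int_0^1\|\nabla u_j\|^2dt$ is the long-time mean dissipation. Put $U_j^2=\int_0^1\|u_j\|^2dt$. The energy balance gives $\epsilon_j\le\|F\|_\infty U_j$. Hence $U_j\asymp1$, the Reynolds number tends to infinity, and Kolmogorov's relation $\epsilon_j\asymp U_j^3$ holds.

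In finite time we can also fix the initial datum, treat all small viscosities, and use an almost Lipschitz force.

**Theorem 2 (fixed datum, full inviscid limit).** Let $\eta\in(0,1)$. There exist a smooth divergence-free datum $u_0\ne0$ and a divergence-free force $F$, smooth on $\mathbb T^3\times[0,1)$, with the following properties. For every $\nu>0$ the Leray–Hopf solution $u^\nu$ on $[0,1]$ is unique, and
$$\liminf_{\nu\to0}\ \nu\int_0^1\|\nabla u^\nu\|^2dt\ge\frac{1-\eta}2\|u_0\|^2,\qquad \lim_{\nu\to0}\int_0^1\!\!\int F\cdot u^\nu\,dx\,dt=0 .$$
The force can be chosen to satisfy either of the following.

**(a)** $F\in C^\infty([0,1];C^\alpha(\mathbb T^3))$ for every $\alpha<1$.

**(b)** $F\in L^1(0,1;C^\alpha(\mathbb T^3))$ for every $\alpha<1/3$, and Richardson's law holds in the following form. Release two independent Brownian fluid particles of diffusivity $\nu$ from one uniformly distributed point at a time $T\in[1-\nu,1)$, and follow them backward in time. Their horizontal positions $X_t,X'_t$, lifted to $\mathbb R^2$, satisfy
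$$c\,s^3\le\mathbb E|X_{T-s}-X'_{T-s}|^2\le C\,s^3\qquad(\nu^\gamma\le s\le T)$$
for all small $\nu$. The constants $c,C,\gamma>0$ do not depend on $\nu,T,s$.

**Scope.** As in [4], the solutions are independent of $x_3$, and the anomaly occurs in the third component. In this class a Lipschitz force keeps the planar vorticity bounded on finite time intervals, and DiPerna–Lions theory [10] then excludes an anomaly. So the Hölder range in (a) is optimal for this class.

Theorem 1 makes no stability claim. The exponent in (b) reflects the Kolmogorov scaling given to the force. We do not treat smooth, time-independent or zero forces.

### Methods

If a mixing Euler flow is driven by its inviscid force, viscosity creates an error of size $\nu$. The strain responsible for mixing also amplifies this error. The two theorems overcome this in different ways.

For Theorem 1 we use viscosity as a switch. A force of very high spatial frequency is almost invisible at viscosity $\nu_j$. At a much smaller viscosity $\nu_{j+1}$ it drives oscillations, and their Reynolds stress can reproduce the viscous force that was present at $\nu_j$. We can therefore adapt the force to $\nu_{j+1}$ while keeping the periodic solutions already found. Reynolds stress corrections, transported phases and gluing come from convex integration [9, 17]. Here the frequency must be arbitrarily large at a fixed small cost in $C^0$, which requires exact steady Euler flows on deformed lattices (Lemma 3.1). The use of generic nondegeneracy is in the spirit of [16].

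For Theorem 2 we use alternating sawtooth shears, as in [14, 15], with a carefully chosen moderate amplitude. Each shear stretches material lines by at least $3.5$ and amplifies velocity errors by at most $e^2$. Diffusion acts at scale $\sqrt\nu$, while the error starts at size $\nu$. Since $e^2<3.5^2$, dissipation occurs while the error is still small. We control the error by velocity–vorticity interpolation as in [2], and relate dissipation to backward particles as in [13].

## 2. Notation

We take $u=(v,\theta)$ and $F=(f,g)$, depending only on $x\in\mathbb T^2$ and $t$. Let $\mathbb P$ be the Leray projector and put
$$\mathcal E(v)=\mathbb P(\partial_tv+v\cdot\nabla v).$$
For divergence-free $f$, (NS) becomes
$$\mathcal E(v)-\nu\Delta v=f,\tag{2.1}$$
$$\partial_t\theta+v\cdot\nabla\theta-\nu\Delta\theta=g.\tag{2.2}$$

A *field* is a smooth, divergence-free, mean-zero planar vector field. Supports refer to time. The operator $\mathcal E$ is additive on fields with disjoint supports, and $\mathcal E(v)=\partial_tv$ for a shear flow. We write
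$$|h|_w=\sup_t\|h(t)\|_{H^{-1}} .$$

Let $S_v^\nu(I)$ be the solution operator of (2.2), with $g=0$, across the time interval $I$. It is a contraction on the space $L^2_0$ of mean-zero functions. For a compactly supported field $v$, let $U_v$ be the unitary operator obtained with $\nu=0$ across the whole support. Let $\Pi_M$ be the projection onto the Fourier modes $0<|\xi|_\infty\le M$.

We use the following standard consequences of a Littlewood–Paley decomposition. For smooth tensors $\Sigma$ and vectors $H$,
$$\|\mathbb P\operatorname{div}\Sigma\|_\infty\lesssim\|\Sigma\|_\infty^{1/2}\|\Sigma\|_{C^2}^{1/2},\qquad\|\mathbb PH\|_\infty\lesssim\|H\|_{C^{1/2}} .\tag{2.3}$$
For a field $w$ with $q=\operatorname{curl}w$, and $0<r<1/2$,
$$\|w\|_\infty\lesssim\|w\|^{1/2}\|q\|_\infty^{1/2},\qquad\|w\|_{C^1}\lesssim\|q\|_\infty\log\frac1r+r^{1/2}\|q\|_{C^{1/2}} .\tag{2.4}$$

## 3. Building blocks for Theorem 1

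### 3.1 Reproducing a viscous force by oscillations

For an invertible $2\times2$ matrix $G$, write $\nabla_G=G^T\nabla_y$ on $\mathbb T^2_y$. Let $\operatorname{div}_G$ and $\Delta_G$ be the associated divergence and Laplacian. In this subsection $\langle\cdot\rangle$ is the average in $y$.

**Lemma 3.1 (cell flows).** There exist an invertible rational matrix $G_0$, a symmetric matrix $R_0$, and functions $\Psi(y;G,R)$ and $P(y;G,R)$ with the following properties. They are smooth for $y\in\mathbb T^2$ and $(G,R)$ near $(G_0,R_0)$, with $R$ symmetric, and $W=\nabla_G^\perp\Psi$ satisfies
$$\operatorname{div}_G(W\otimes W+P\,\mathrm{Id})=0,\qquad\langle W\otimes W\rangle=R,\qquad\langle P\rangle=0 .$$

*Proof.* Choose $G_*$ with $|G_*^T\xi|^2=\xi_1^2-\xi_1\xi_2+\xi_2^2$. On even functions, the kernel of $\Delta_{G_*}+4\pi^2$ is spanned by
$$c_i=\cos(2\pi k_i\cdot y),\qquad k_1=(1,0),\quad k_2=(0,1),\quad k_3=(1,1).$$
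Put $\Psi_a=\sum a_ic_i$. We seek $p\in\mathbb R^3$ and an even $\phi\in H^4$, orthogonal to the $c_i$, such that $\Psi=\Psi_a+\phi$ solves
$$\Delta_G\Psi+(4\pi^2+p_1)\Psi+p_2\Psi^2+p_3\Psi^3=0.\tag{3.1}$$
When $G=G_*$, the pair $(\phi,p)=0$ is a solution for every $a$. The linearization there is
$$(\phi,p)\mapsto(\Delta_{G_*}+4\pi^2)\phi+p_1\Psi_a+p_2\Psi_a^2+p_3\Psi_a^3 .$$
The coefficients of $c_i$ in $\Psi_a$, $\Psi_a^2$ and $\Psi_a^3$ are, respectively,
$$a_i,\qquad a_1a_2a_3/a_i,\qquad\tfrac34a_i(2|a|^2-a_i^2).$$
At $a=(1,2,3)$ these three vectors are independent: multiplying the $i$-th entries by $a_i$ reduces the determinant to a Vandermonde determinant in the $a_i^2$. The linearization is therefore an isomorphism onto the even functions in $H^2$.

The implicit function theorem solves (3.1) for $(G,a)$ near $(G_*,(1,2,3))$. By elliptic regularity the solution is smooth in $(y,G,a)$.

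Equation (3.1) has the form $\Delta_G\Psi=\Phi'(\Psi)$. Hence $W$ is a steady Euler flow with pressure $\Phi(\Psi)-|W|^2/2$. Subtracting the mean gives $P$.

At $G=G_*$ we have
$$\langle W\otimes W\rangle=2\pi^2\sum_i a_i^2\,n_i\otimes n_i,\qquad n_i=(G_*^Tk_i)^\perp .$$
The $n_i$ are pairwise nonparallel, so the $n_i\otimes n_i$ form a basis of the symmetric matrices. We may thus use $R=\langle W\otimes W\rangle$ as a parameter in place of $a$, for $(G,R)$ near some $(G_*,R_0)$. Finally, take a rational $G_0$ close to $G_*$. ∎

In the next lemma, the essential point is that $\nu_*$ does not depend on $r$.

**Lemma 3.2.** Let $E$ be a field compactly supported in a bounded open interval $J$, and let $\beta>0$. There is $\nu_*>0$ with the following property. For every $\nu\in(0,\nu_*)$ and every $r>0$, there is a field $E'$ compactly supported in $J$ such that
$$\mathcal E(E')=\mathcal E(E)-\nu\Delta E+e,\qquad\|E'-E\|_\infty+\|e\|_\infty\le\beta,\qquad|e|_w\le r .$$

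*Proof.* **Step 1: move the defect to a time window.** Let $V$ solve the Euler equation $\mathcal E(V)=\mathcal E(E)-\nu\Delta E$ on $J$, starting from rest. By the usual $H^k$ stability estimates, $V\to E$ in $C^\infty$ as $\nu\to0$.

Fix open intervals $I'\Subset I\Subset J$ lying after the support of $E$. Let $\zeta(t)$ be smooth, equal to $1$ before $I'$ and to $0$ after $I'$. Put $b=\zeta V$. Then
$$\mathcal E(b)=\mathcal E(E)-\nu\Delta E+h,$$
where $h$ is a field supported in $\overline{I'}$. As $\nu\to0$, we have $b\to E$ and $h\to0$ in $C^\infty$. The symmetric tensor
$$S=-\nabla\Delta^{-1}h-(\nabla\Delta^{-1}h)^T$$
satisfies $\operatorname{div}S=-h$.

Let $A$ be the back-to-labels map of $b$ on $I$. That is, $(\partial_t+b\cdot\nabla)A=0$, with $A=x$ at the left end of $I$. For a constant $a\in(0,1)$, put
$$G=G_0\nabla A,\qquad R=R_0+a^{-2}S .$$
For fixed $a$, we have $(b,G,R)\to(0,G_0,R_0)$ in $C^\infty(\mathbb T^2\times I)$. Take $\nu$ so small, depending on $a$, that $(G,R)$ stays in a fixed compact subset of the domain of Lemma 3.1 and the difference from the limit is at most $1$ in $C^{10}$. The constants $C$ below are then independent of $a$, $\nu$ and the frequency $N$.

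**Step 2: add oscillations.** Let $N$ be a large integer for which $NG_0$ is an integer matrix. For a smooth profile $H(y,x,t)$, periodic in $y$ and $x$, write
$$[H](x,t)=H(NG_0A(x,t),x,t).$$
This function is periodic in $x$, and
$$\nabla[H]=[N\nabla_GH+\nabla_xH],\qquad(\partial_t+b\cdot\nabla)[H]=[(\partial_t+b\cdot\nabla_x)H].\tag{3.2}$$
Regard $\Psi,P,W$ as profiles through $G(x,t)$ and $R(x,t)$. Fix $\chi\in C_c^\infty(I)$ equal to $1$ on $I'$, and define
$$w=\frac{a\chi}N\nabla^\perp[\Psi]=a\chi\,[W+N^{-1}W_1],\qquad W_1=\nabla_x^\perp\Psi,\qquad E'=b+w .$$
Since $\mathbb P$ annihilates gradients,
$$e=h+\mathbb P\Big((\partial_t+b\cdot\nabla)w+w\cdot\nabla b+\operatorname{div}\big(w\otimes w+a^2\chi^2[P]\,\mathrm{Id}\big)\Big).$$
Expand using (3.2). The term of order $N$ vanishes by Lemma 3.1, so
$$e=h+\mathbb P[H_0+N^{-1}H_1+N^{-2}H_2].$$
The profiles $H_i$ do not depend on $N$, and
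$$\begin{aligned}H_0={}&a(\partial_t+b\cdot\nabla_x)(\chi W)+a\chi W\cdot\nabla b\\&+a^2\chi^2\operatorname{div}_x(W\otimes W+P\,\mathrm{Id})+a^2\chi^2\operatorname{div}_G(W\otimes W_1+W_1\otimes W).\end{aligned}$$
Because $\langle W\rangle=0$ and $\langle P\rangle=0$,
$$\langle H_0\rangle=a^2\chi^2\operatorname{div}R=-h .$$

**Step 3: estimate the remainder.** Put $\Sigma=\nabla_G\Delta_G^{-1}(H_0-\langle H_0\rangle)$, so that $\operatorname{div}_G\Sigma=H_0+h$. By (3.2),
$$e=N^{-1}\mathbb P\operatorname{div}[\Sigma]+N^{-1}\mathbb P[H_1+N^{-1}H_2-\operatorname{div}_x\Sigma].$$
We have $\|[\Sigma]\|_\infty\le Ca$ and $\|[\Sigma]\|_{C^2_x}\le CaN^2$. The last bracket is $O(1)$ in $L^\infty$ and $O(N^{1/2})$ in $C^{1/2}_x$. Hence (2.3) gives
$$\|e\|_\infty\le Ca+CN^{-1/2},\qquad|e|_w\le CN^{-1},\qquad\|E'-E\|_\infty\le\|b-E\|_\infty+Ca .$$
Choose $a$ in terms of $\beta$, then $\nu_*$, and finally $N$ in terms of $\beta$ and $r$. ∎

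### 3.2 Mixers and dissipators

**Lemma 3.3 (mixers).** Given open intervals $O^-,O^+$ and $\beta>0$, the following holds for all sufficiently large $M$. For every contraction $T$ on $L^2_0$, every $M'$ and every $r>0$, there are fields $z^\pm$ compactly supported in $O^\pm$ with
$$\|z^\pm\|_\infty+\|\mathcal E(z^\pm)\|_\infty\le\beta,\qquad|\mathcal E(z^\pm)|_w\le r,$$
$$\|\Pi_{M'}U_{z^+}TU_{z^-}\Pi_{M'}\|\le\|\Pi_MT\Pi_M\|+\beta .$$

*Proof.* In each interval take
$$z=b\,a_1(t)\sin(2\pi N_1x_2)\,e_1+b\,a_2(t)\sin(2\pi N_2x_1)\,e_2,\tag{3.3}$$
where $a_1,a_2$ are bumps of integral $1$ supported in disjoint subintervals. Fix $b>0$ so small that the first bound holds. The second holds for all large frequencies.

The first shear multiplies $e^{2\pi i\xi\cdot x}$ by $\exp(-2\pi ib\xi_1\sin2\pi N_1x_2)$. As $N_1\to\infty$, its transport operator converges in the weak operator topology to the Fourier multiplier $\mathsf J_0(2\pi b\xi_1)$, where $\mathsf J_0$ is the Bessel function. The second shear behaves in the same way.

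Send the four frequencies to infinity one after another. The iterated weak limit of $U_{z^+}TU_{z^-}$ is $\mathfrak mT\mathfrak m$, where
$$\mathfrak m(\xi)=\mathsf J_0(2\pi b\xi_1)\,\mathsf J_0(2\pi b\xi_2).$$
After compression by the finite-rank projection $\Pi_{M'}$, these limits hold in norm. Finally,
$$\|\mathfrak mT\mathfrak m\|\le\|\Pi_MT\Pi_M\|+2\sup_{|\xi|_\infty>M}|\mathfrak m(\xi)|,$$
and the last term is less than $\beta/2$ for large $M$. ∎

The next flow destroys all high frequencies of a scalar at a chosen viscosity. At zero viscosity, the same force returns every particle to its starting point.

**Lemma 3.4 (dissipators).** Given a bounded open interval $I$ and $\beta>0$, there is $\kappa>0$ such that the following holds for all sufficiently large $M$ and all integers $N>2M$. There is a field $d$ compactly supported in $I$ such that, for every $\nu\in[\kappa N^{-2},2\kappa N^{-2}]$:

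1. $\mathcal E(d)-\nu\Delta d=\mathcal E(\tilde d)$ for a field $\tilde d$ compactly supported in $I$ with $U_{\tilde d}=\mathrm{Id}$.
2. $\|d\|_\infty+\|\tilde d\|_\infty+\|\mathcal E(\tilde d)\|_\infty\le\beta$ and $|\mathcal E(\tilde d)|_w\le\beta/N$.
3. The operator $D=S_d^\nu(I)$ satisfies $\|D(1-\Pi_M)\|\le\beta$ and $\|(1-\Pi_M)D\|\le\beta$.

*Proof.* Split $I$ into four equal parts and set $d=0$ on the first and last. Choose $\kappa$ so that the heat operator $H$ across one part satisfies
$$\|H(1-\Pi_{N/2})\|\le e^{-\pi^2\kappa|I|/4}\le\beta/3 .\tag{3.4}$$
On the second part take $d=b\,a(t)\sin(2\pi Nx_2)e_1$. Here $a$ is smooth, compactly supported in that part, equal to $1$ on some subinterval $I_1$, and satisfies $\int a\,dt=\int ta\,dt=0$. On the third part do the same with the coordinates exchanged.

Put $\mu=\nu N^2\in[\kappa,2\kappa]$. Define $\tilde d$ by replacing $a$ with $a+4\pi^2\mu\int_{-\infty}^ta$. This function has compact support in the same part and has zero integral, which proves (1). Fixing $b>0$ small gives (2).

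For (3), write $D=HD_2D_1H$. The operator $D_i$ commutes with the projection $P_i$ onto $|\xi_i|\le M$. We claim that for large $M$, uniformly in $N$ and $\mu$,
$$\|D_i(1-P_i)\|\le\beta/3 .\tag{3.5}$$
This is an enhanced dissipation estimate of the kind studied in [7]. We give a direct proof for $i=1$; the case $i=2$ is identical.

Restrict to one mode $\xi_1$, remove the damping factor $e^{-4\pi^2\nu\xi_1^2t}$, and put $y=Nx_2\in\mathbb R/N\mathbb Z$. The equation becomes
$$\partial_t\phi+i\lambda a(t)\sin(2\pi y)\phi=\mu\,\partial_y^2\phi,\qquad\lambda=2\pi b\xi_1 .$$
For data of norm $1$, the norm $\|\phi(t)\|$ is nonincreasing and $\int\|\partial_y\phi\|^2dt\le1/(2\mu)$.

For $0<h<1/2$, put $\varrho=\phi(y+h)\overline{\phi(y)}$ and $c(y)=\cos(2\pi y+\pi h)$. On $I_1$,
$$\partial_t\varrho+2i\lambda\sin(\pi h)\,c\varrho=\mu\,\partial_y^2\varrho-2\mu\,\partial_y\phi(y+h)\,\overline{\partial_y\phi(y)} .$$
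Multiplying by $c$ and integrating gives $|\int_{I_1}\int c^2\varrho|\le C/(|\lambda|h)$. Also $\|\varrho-|\phi|^2\|_{L^1}\le h\|\partial_y\phi\|$. Taking $h=|\lambda|^{-1/2}$, we obtain
$$\int_{I_1}\int c^2|\phi|^2\le C|\lambda|^{-1/2}.$$
Sobolev's inequality on each unit interval gives $\int_{\{|c|\le\vartheta\}}|\phi|^2\le C\vartheta\|\phi\|_{H^1}^2$. With $\vartheta=|\lambda|^{-1/6}$ it follows that
$$\int_{I_1}\|\phi\|^2dt\le C|\lambda|^{-1/6}.$$
The constants do not depend on $N$ or $\mu$. Since $\|\phi\|$ is nonincreasing, (3.5) follows.

By (3.5), $D$ is within $2\beta/3$ of $HD_2\Pi_MD_1H$. Each $D_i$ preserves frequencies modulo $N\mathbb Z^2$. No frequency with $M<|\xi|_\infty\le N/2$ is congruent to one with $|\xi|_\infty\le M$. Thus
$$\Pi_MD_1(\Pi_{N/2}-\Pi_M)=0=(\Pi_{N/2}-\Pi_M)D_2\Pi_M .$$
Together with (3.4), this proves (3). ∎

### 3.3 Persistence of periodic solutions

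**Lemma 3.5.** Let $v$ be a $1$-periodic field. For every $\nu>0$ outside a countable set, and every $\beta>0$, there is $r>0$ with the following property. Suppose $f$ is continuous, $1$-periodic, divergence-free and mean-zero, and
$$|f-\mathcal E(v)+\nu\Delta v|_w\le r .$$
Then (2.1) has a mean-zero $1$-periodic strong solution $\hat v$ with
$$\sup_t\|\hat v-v\|\le\beta,\qquad\|S^\nu_{\hat v}(I)-S^\nu_v(I)\|\le\beta\quad\text{for all intervals }I\subset[0,1].$$

*Proof.* Let $\mathcal V$ be the space of mean-zero divergence-free $H^1$ vector fields. On the time circle $\mathbb T=\mathbb R/\mathbb Z$, set
$$\mathcal X=L^2(\mathbb T;\mathcal V)\cap H^1(\mathbb T;\mathcal V'),\qquad\mathcal Y=L^2(\mathbb T;\mathcal V').$$
In two dimensions $\mathcal X$ embeds continuously in $C_tL^2_x\cap L^4_{t,x}$ and compactly in $L^2_{t,x}$. Hence $\mathcal E-\nu\Delta$ is a smooth map from $\mathcal X$ to $\mathcal Y$. Its derivative at $v$ is
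$$w\mapsto(\partial_t-\nu\Delta)w+\mathbb P\operatorname{div}(v\otimes w+w\otimes v).$$
By Fourier series, the first term is an isomorphism of the complexified spaces whenever $\operatorname{Re}\nu>0$. The second term is compact. For large real $\nu$ the energy estimate shows that the sum is injective, and hence invertible. By the analytic Fredholm theorem it is invertible for all $\nu>0$ outside a countable set.

For such $\nu$, the inverse function theorem gives a solution $\hat v$, and $\hat v\to v$ in $\mathcal X$ as $r\to0$. Since $f\in L^\infty_tL^2_x$, standard two-dimensional regularity gives $\hat v\in L^\infty_tH^1\cap L^2_tH^2$.

Let $\theta$ and $\hat\theta$ solve (2.2) with $g=0$, the same datum $\theta_0$, and drifts $v$ and $\hat v$. The energy estimate and Ladyzhenskaya's inequality give
$$\sup_t\|\hat\theta-\theta\|\le\nu^{-1/2}\|\hat v-v\|_{L^4_{t,x}}\|\theta\|_{L^4_{t,x}}\le C_\nu\|\hat v-v\|_{\mathcal X}\|\theta_0\| .$$
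This proves the last assertion. ∎

## 4. Proof of Theorem 1

**Parameters fixed in advance.** Let $\beta_j=2^{-j}/100$ for $j\ge0$. Choose concentric open intervals $J_0\Subset J_1\Subset\cdots\subset(\frac1{10},\frac25)$. Halve each of the two components of $J_{j+1}\setminus J_j$. Up to endpoints, $J_{j+1}$ then consists of five consecutive intervals
$$O_j^-,\quad I_j^-,\quad J_j,\quad I_j^+,\quad O_j^+ .$$
Choose $M_j$ large enough for Lemma 3.3 on $O_j^\pm$ and for Lemma 3.4 on $I_j^\pm$, both with tolerance $\beta_j$. The intervals $I_j^\pm$ have equal length, so one constant $\kappa_j$ serves for both.

We construct fields $E_j$, compactly supported in $J_j$, such that
$$\|\Pi_{M_j}U_{E_j}\Pi_{M_j}\|\le\frac18+2\sum_{i<j}\beta_i<\frac14 .\tag{4.1}$$
Along the way we choose viscosities $\nu_j$ and radii $r_j$, starting from $r_{-1}=1$. All fields are extended $1$-periodically in time.

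For $E_0$, take (3.3) in $J_0$ with $b$ so large that $\sup_{\xi\ne0}|\mathfrak m(\xi)|<1/8$. Suitable large frequencies then give (4.1). Now suppose that $E_j$ and $r_{j-1}$ have been chosen.

**Step 1: choose the viscosity.** The energy estimate for the transport equation gives, for any field $E'$ supported in $J_j$,
$$\|(U_{E'}-U_{E_j})\Pi_{M_j}\|\le C_j\|E'-E_j\|_\infty,\tag{4.2}$$
where $C_j\ge1$ depends only on $E_j$ and $M_j$. Let $\nu_*$ be given by Lemma 3.2 for $E_j$, $J_j$ and tolerance $\beta_j/C_j$.

For large $N$, take the dissipators $d^\pm$ in $I_j^\pm$ and put
$$v_j=E_j+d^-+d^+ .$$
Choose $\nu_j\in[\kappa_jN^{-2},2\kappa_jN^{-2}]$ outside the exceptional set of Lemma 3.5 for $v_j$. Define
$$f_j=\mathcal E(v_j)-\nu_j\Delta v_j=\mathcal E(E_j)-\nu_j\Delta E_j+\mathcal E(\tilde d^-)+\mathcal E(\tilde d^+).\tag{4.3}$$
The field $E_j$ is fixed and smooth, so $S^\nu_{E_j}(J_j)\to U_{E_j}$ strongly as $\nu\to0$. We can therefore take $N$ so large that $\nu_j<\min(\nu_*,2^{-j})$ and
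$$\|\Pi_{M_j}S^{\nu_j}_{E_j}(J_j)\Pi_{M_j}\|\le\frac14,$$
$$\|f_j-\mathcal E(E_j)\|_\infty\le3\beta_j,\qquad|f_j-\mathcal E(E_j)|_w\le r_{j-1}/4 .\tag{4.4}$$
The dissipators act immediately before and after $J_j$. By Lemma 3.4(3),
$$\|S^{\nu_j}_{v_j}([0,\tfrac12])\|\le\frac14+2\beta_j .\tag{4.5}$$

**Step 2: choose the radius.** Take $r_j\le r_{j-1}/2$ small enough for Lemma 3.5, applied to $v_j$, $\nu_j$ and $\beta_j$.

**Step 3: construct the next field.** Apply Lemma 3.2 to $E_j$ with $\nu=\nu_j$ and $r=r_j/8$, obtaining $E_j'$. Apply Lemma 3.3 with $T=U_{E_j'}$, $M'=M_{j+1}$ and $r=r_j/16$, obtaining $z^\pm$. Set
$$E_{j+1}=z^-+\tilde d^-+E_j'+\tilde d^++z^+ .$$
Since $U_{\tilde d^\pm}=\mathrm{Id}$, we have $U_{E_{j+1}}=U_{z^+}U_{E'_j}U_{z^-}$. Lemma 3.3 and (4.2) give (4.1) for $j+1$.

The five summands have disjoint supports. Comparing with (4.3), we find
$$\|\mathcal E(E_{j+1})-f_j\|_\infty\le3\beta_j,\qquad|\mathcal E(E_{j+1})-f_j|_w\le r_j/4 .\tag{4.6}$$
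Also $\|E_{j+1}-E_j\|_\infty\le5\beta_j$. This completes the induction, and shows that $\sup_j\|v_j\|_\infty<\infty$.

**The planar force.** By (4.4) and (4.6),
$$\|f_{j+1}-f_j\|_\infty\le6\beta_j,\qquad|f_{j+1}-f_j|_w\le r_j/2 .$$
Thus $f_j$ converges uniformly to a continuous, periodic, divergence-free, mean-zero force $f$. Moreover,
$$|f-f_j|_w\le r_j\qquad\text{for every }j.$$
Lemma 3.5 now gives, for every $j$, a periodic solution $\hat v_j$ of (2.1) with viscosity $\nu_j$ and **the same force $f$**. These solutions are bounded in $L^\infty_tL^2_x$, uniformly in $j$. Write $S_j(I)=S^{\nu_j}_{\hat v_j}(I)$. By (4.5),
$$\|S_j([0,\tfrac12])\|\le\frac14+3\beta_j\le\frac12 .\tag{4.7}$$

**The third component.** Let $g_0=\sqrt2\sin2\pi x_1$. Let $\chi\ge0$ be a smooth bump of integral $1$ supported in $(\frac12,1)$, extended periodically. Put $g=\chi(t)g_0$. The period map of (2.2) with drift $\hat v_j$ is
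$$\theta(0)\mapsto S_j([0,1])\theta(0)+h_j,\qquad h_j=\int_{1/2}^1\chi(s)\,S_j([s,1])g_0\,ds .$$
Clearly $\|h_j\|\le1$. Since $v_j=0$ on $[\frac12,1]$, the operator $S_j([s,1])$ is within $\beta_j$ of $e^{\nu_j(1-s)\Delta}$. Hence $h_j\to g_0$ in $L^2$.

By (4.7) the period map has a unique fixed point in $L^2_0$. The corresponding periodic solution $\theta_j$ satisfies
$$\tfrac23\|h_j\|\le\|\theta_j(0)\|\le2,\qquad\sup_t\|\theta_j(t)\|\le3 .$$
There is no source on $[0,\frac12]$, so the energy identity and (4.7) give
$$\nu_j\int_0^{1/2}\|\nabla\theta_j\|^2dt=\frac{\|\theta_j(0)\|^2-\|\theta_j(\frac12)\|^2}2\ge\frac38\|\theta_j(0)\|^2\ge\frac16\|h_j\|^2\longrightarrow\frac16 .$$
Finally, $\hat v_j\in L^2_tL^\infty_x$, so $\theta_j\in L^\infty_tH^1\cap L^2_tH^2$. Thus $u_j=(\hat v_j,\theta_j)$ is a strong solution of (NS) with $F=(f,g)$. This proves Theorem 1. ∎

## 5. Proof of Theorem 2

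This section is independent of Sections 3 and 4.

### 5.1 The force

Fix $0<\delta\le1/60$. Implicit constants may depend on $\delta$. For $n\ge0$ let
$$N_n=2^{\lfloor n/100\rfloor},\qquad\rho_n=\frac{\delta}{(n+1)^2N_n}.$$
Mollify the sawtooth $\operatorname{dist}(\cdot,N_n^{-1}\mathbb Z)$ with a standard kernel supported in $[-\rho_n,\rho_n]$, and subtract the mean. Call the result $Z_n$. Then
$$|Z_n|\le N_n^{-1},\qquad|Z_n'|\le1,\qquad\|Z_n\|_{C^3}\lesssim\rho_n^{-2}.$$
Moreover, $Z_n'=\pm1$ at distance greater than $\rho_n$ from the set of corners $(2N_n)^{-1}\mathbb Z$.

Define the step lengths by
$$\tau_n=c(n+1)^{-2}\ \text{ in case (a)},\qquad\tau_n=cN_n^{-2/3}\ \text{ in case (b)},$$
with $c$ chosen so that $\sum\tau_n=1$. In both cases $\tau_n\gtrsim1/N_n$. Let $t_n=\sum_{i<n}\tau_i$, and call $[t_n,t_{n+1}]$ *step $n$*.

Write $e(n)=e_1$ for even $n$ and $e(n)=e_2$ for odd $n$. Fix a nonnegative $a\in C_c^\infty(\frac12,1)$ of integral $1$. On step $n$ define
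$$v(x,t)=\frac4{\tau_n}\,a\Big(\frac{t-t_n}{\tau_n}\Big)\,Z_n\big(x\cdot e(n+1)\big)\,e(n).$$
Note that $v=0$ on the first half of each step. With an integer $m$ to be chosen, set
$$f=\partial_tv=\mathcal E(v),\qquad F=(f,0),\qquad u_0=(0,0,\sin2\pi mx_1).$$
On step $n$,
$$\|\partial_t^kf\|_{C^\alpha}\lesssim_k\tau_n^{-k-2}N_n^{\alpha-1}\qquad(0\le\alpha<1).\tag{5.1}$$
This gives the regularity of $F$ claimed in (a) and (b).

Let $(v^\nu,\theta^\nu)$ solve (2.1)–(2.2) with these data. The solution is smooth for $t<1$. By weak–strong uniqueness, and weak continuity at $t=1$, it is the only Leray–Hopf solution.

### 5.2 The viscous error

Define the integer $K$ by $10^{-K-1}<\nu\le10^{-K}$, and put $w=v^\nu-v$.

**Lemma 5.1.** We have $\sup_{t\le t_{K+1}}\|w(t)\|_{C^1}\le\beta:=C\,(0.85)^K$.

*Proof.* All suprema are over $[0,t_{K+1}]$. Put
$$\G=1+\sup\|v\|_{C^3}\lesssim(K+1)^4\,2^{3K/100}.$$
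The error starts from zero and solves
$$\partial_tw+\mathbb P(v^\nu\cdot\nabla w+w\cdot\nabla v)=\nu\Delta w+\nu\Delta v .$$
For a shear flow, $|w\cdot(w\cdot\nabla v)|\le\frac12|\nabla v||w|^2$. On each step, $\int\|\nabla v\|_\infty dt\le4$. The energy estimate therefore gives
$$\sup\|w\|\lesssim\nu\G e^{2K}.$$

Let $q=\operatorname{curl}w$ and $\omega=\operatorname{curl}v$. Then
$$\partial_tq+v^\nu\cdot\nabla q-\nu\Delta q=-w\cdot\nabla\omega+\nu\Delta\omega .\tag{5.2}$$
By the maximum principle and (2.4), the number $Q=\sup\|q\|_\infty$ satisfies
$$Q\lesssim\G\,(\sup\|w\|)^{1/2}Q^{1/2}+\nu\G .$$
Since $e^2\,2^{9/100}<8$, it follows that
$$Q\lesssim\nu\G^3e^{2K}\lesssim(0.8)^K .$$

Apply Duhamel's formula for the heat equation to (5.2), writing $v^\nu\cdot\nabla q=\operatorname{div}(v^\nu q)$. Both $v^\nu q$ and the right side of (5.2) are $O(\G)$. Hence $\sup\|q\|_{C^{1/2}}\lesssim\nu^{-3/4}\G\lesssim\nu^{-1}$. The second inequality in (2.4), with $r=\nu^4$, gives
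$$\sup\|w\|_{C^1}\lesssim(K+1)(0.8)^K+\nu\lesssim(0.85)^K .\qquad\blacksquare$$

For later times we use only the energy inequality. Since $v(t_{K+1})=0$,
$$\|v^\nu(t)\|\le\beta+\int_{t_{K+1}}^1\|f\|\,dt\lesssim\beta+\sum_{n>K}\frac1{N_n\tau_n}\qquad(t\ge t_{K+1}).\tag{5.3}$$
Thus $v^\nu\to v$ in $L^\infty(0,1;L^2)$. In particular, the work done by the force tends to $\int_0^1\int\partial_tv\cdot v=0$, as claimed.

### 5.3 Spreading of backward particles

Fix $T\in[t_{K+1},1)$. Let $x$ be uniform on $[0,1)^2$, and let $B$ be an independent planar Brownian motion. Define the backward trajectory in $\mathbb R^2$ by
$$X_t=x-\int_t^Tv^\nu(X_{t'},t')\,dt'+\sqrt{2\nu}\,B_{T-t}.$$
By incompressibility, $X_t$ is uniform modulo $\mathbb Z^2$ for every $t$. Put $y_n=X_{t_n}\cdot e(n)$.

**Lemma 5.2.** Let $\nu$ be small and $0\le k\le K/20$. On an extension of the probability space, there exist a $\sigma$-algebra $\mathcal G\supset\sigma(x)$ and a $\mathcal G$-measurable variable $L\ge0$ such that:

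1. On $\{L>0\}$, the conditional law of $y_k$ given $\mathcal G$ is carried by an interval of length $L$, with density $(1+O(K\beta))/L$.
2. For all $d>0$, $\Pr(L<d)\le15\delta+4dN_k$.

*Proof.* We adapt the usual construction of local unstable manifolds for maps with singularities.

**Step 1: a short initial curve.** On $[t_K,t_K+\tau_K/2]$ the drift is $w$. Decompose the $e(K)$-component of the noise on this interval into a Brownian bridge and a linear part with total increment $s_0\sqrt{\tau_K/2}$. The variable $s_0$ is a standard Gaussian, independent of $x$ and of the rest of the noise.

Write the Gaussian law as a mixture of uniform laws. To do so, choose $(s_0,h)$ uniformly under the graph of the Gaussian density $\varphi$, and define $R>0$ by $\varphi(R)=h$. Given $R$, the variable $s_0$ is uniform on $(-R,R)$. Since $\mathbb E[1/R]=2\varphi(0)<1$,
$$\Pr(R-|s_0|<z)\le z\qquad(z>0).\tag{5.4}$$

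Condition on $x$, $R$ and the rest of the noise, and replace $s_0$ by a parameter $s\in(-R,R)$. Differentiating the integral equation in $s$ gives
$$\partial_sX_{t_K}=\sqrt{\nu\tau_K}\,\big(e(K)+O(\beta)\big),\qquad\sqrt{\nu\tau_K}\gtrsim3.2^{-K}.\tag{5.5}$$

Discard the event that the Brownian motion oscillates by more than $\nu^{-1/4}$ during the physical times $[0,t_K]$, and set $L=0$ there. This event does not involve $s_0$. Its probability is at most $\delta$ for small $\nu$.

**Step 2: expansion and distortion.** Let $\mathcal C_n\subset\mathbb R$ be the closed $2\rho_n$-neighbourhood of the corners of $Z_n$. During step $n<K$, the coordinate $X\cdot e(n+1)$ changes by at most $\beta+\sqrt2\,\nu^{1/4}<\rho_n$.

Thus, if $y_{n+1}\notin\mathcal C_n$, then $Z_n'$ is constant and equal to $\pm1$ along the trajectory. By Lemma 5.1, the Jacobian of the backward step is
$$\mathrm{Id}\mp4\,e(n)\otimes e(n+1)+O(\beta).$$
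Write $\partial_sX_{t_n}=y_n'\,\big(e(n)+\sigma_ne(n+1)\big)$, where $y_n'=\partial_sy_n$. If $|\sigma_{n+1}|\le1/3$, then
$$\frac{y_n'}{y_{n+1}'}=\sigma_{n+1}\mp4+O(\beta),\qquad\sigma_n=\frac1{\sigma_{n+1}\mp4}+O(\beta).\tag{5.6}$$
For small $\nu$ this gives
$$|\sigma_n|\le\tfrac13,\qquad|y_n'|\ge3.5\,|y'_{n+1}|.\tag{5.7}$$
The induction starts from $\sigma_K=O(\beta)$.

Let $I_K=(-R,R)$. For $n<K$, let $I_n$ be the connected component containing $s_0$ of
$$\{s\in(-R,R):\ y_{i+1}(s)\notin\mathcal C_i\text{ for all }n\le i<K\}.$$
Set $I_n=\emptyset$ if $s_0$ is not in this set.

On $I_k$ all the signs in (5.6) are constant. The maps $\sigma\mapsto1/(\sigma\mp4)$ have Lipschitz constant at most $1/9$ on $[-\frac13,\frac13]$. Hence each $\sigma_n$, $n\ge k$, varies by $O(\beta)$ on $I_k$. It follows that $y_k'$ is a constant times $1+O(K\beta)$ there.

Let $\mathcal G$ be generated by the conditioned variables together with $I_k$, and let $L$ be the length of $y_k(I_k)$. Given $\mathcal G$, the variable $s_0$ is uniform on $I_k$ whenever this interval is nonempty. This proves (1).

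**Step 3: the length.** Let $r_n$ be the distance from $y_n(s_0)$ to $\mathbb R\setminus y_n(I_n)$. Let $d_n=\operatorname{dist}(y_{n+1}(s_0),\mathcal C_n)$. By (5.7), $r_n\ge3.5\min(r_{n+1},d_n)$. Therefore, outside the discarded event,
$$L\ge r_k\ge\min\Big(3.5^{K-k}r_K,\ \min_{k\le n<K}3.5^{\,n+1-k}d_n\Big).$$
By (5.5), $r_K\gtrsim3.2^{-K}(R-|s_0|)$. Since $y_{n+1}(s_0)$ is uniform modulo $1$,
$$\Pr(d_n<z)\le\frac{8\delta}{(n+1)^2}+4N_nz .$$
Using (5.4), the bound $N_n\le2^{n-k}N_k$, and a union bound, we obtain
$$\Pr(L<d)\le\delta+Cd\,3.2^K3.5^{k-K}+14\delta+3dN_k .$$
We have $k\le K/20$ and $3.5^{0.95}>3.2$. So the second term is at most $d$ for small $\nu$, which proves (2). ∎

### 5.4 Dissipation

Take $T=t_{K+1}$ and $k=0$. The Feynman–Kac formula gives
$$\theta^\nu(x,T)=\mathbb E[\sin2\pi my_0\mid x].$$
On $\{L\ge d\}$, Lemma 5.2(1) gives
$$\big|\mathbb E[\sin2\pi my_0\mid\mathcal G]\big|\le\frac1{md}+O(K\beta).$$
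Choose $d=m^{-1/2}$. Since $|\theta^\nu|\le1$,
$$\|\theta^\nu(T)\|^2\le\|\theta^\nu(T)\|_{L^1}\le15\delta+5m^{-1/2}+O(K\beta).$$
Fix $\delta$ and $m$ so that $15\delta+5m^{-1/2}<\eta/2=\eta\|u_0\|^2$. Because $K\beta\to0$, for every sufficiently small $\nu$ we have
$$\nu\int_0^1\|\nabla u^\nu\|^2dt\ge\frac{\|u_0\|^2-\|\theta^\nu(T)\|^2}2\ge\frac{1-\eta}2\|u_0\|^2 .$$

### 5.5 Richardson's law

In case (b) we have $1-t_n\asymp N_n^{-2/3}$. In particular $1-\nu\ge t_{K+1}$ for small $\nu$.

Let $T\in[1-\nu,1)$ and $\nu^\gamma\le s\le T$. Define $k$ by $T-s\in[t_k,t_{k+1})$. Then $s\asymp N_k^{-2/3}$. If $\gamma>0$ is small enough, this implies $k\le K/20$ for all small $\nu$.

*Lower bound.* Lemma 5.2(2), with $d=1/(16N_k)$ and $\delta\le1/60$, gives $\Pr(L\ge d)\ge1/2$. The two particles are independent given $x$. Hence
$$\mathbb E|X_{t_k}-X'_{t_k}|^2\ge2\,\mathbb E\operatorname{Var}(y_k\mid x)\ge2\,\mathbb E\operatorname{Var}(y_k\mid\mathcal G)\gtrsim N_k^{-2}\asymp s^3 .$$
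On step $k$ we have $\int\|\nabla v^\nu\|_\infty dt\le5$. Grönwall's inequality and Doob's inequality give
$$\mathbb E|X_{t_k}-X'_{t_k}|^2\lesssim\mathbb E|X_{T-s}-X'_{T-s}|^2+\nu .$$
For $\gamma<1/3$ we have $\nu=o(s^3)$, and the lower bound follows.

*Upper bound.* We use Constantin's displacement estimate [8] in its stochastic form. Since each $X_t$ is uniform on the torus, Minkowski's inequality gives
$$\big(\mathbb E|X_{T-s}-x|^2\big)^{1/2}\le\int_{T-s}^T\|v^\nu(t)\|\,dt+2\sqrt{\nu s}.$$
On step $n$, $\|v\|_\infty\lesssim N_n^{-1/3}$. Also $\beta\lesssim N_K^{-1/3}$. Lemma 5.1 and (5.3) therefore give
$$\|v^\nu(t)\|\lesssim N_k^{-1/3}\asymp s^{1/2}\qquad\text{for all }t\ge t_k .$$
Thus $\mathbb E|X_{T-s}-x|^2\lesssim s^3$. The same bound holds for $X'$, and the triangle inequality completes the proof of Theorem 2. ∎

## References

1. S. Armstrong, V. Vicol, *Anomalous diffusion by fractal homogenization*, Ann. PDE 11 (2025).
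2. C. Bardos, Y. Guo, W. Strauss, *Stable and unstable ideal plane flows*, Chinese Ann. Math. Ser. B 23 (2002).
3. E. Bruè, M. Colombo, G. Crippa, C. De Lellis, M. Sorella, *Onsager critical solutions of the forced Navier–Stokes equations*, Commun. Pure Appl. Anal. 23 (2024).
4. E. Bruè, C. De Lellis, *Anomalous dissipation for the forced 3D Navier–Stokes equations*, Comm. Math. Phys. 400 (2023).
5. A. Cheskidov, *Dissipation anomaly and anomalous dissipation in incompressible fluid flows*, arXiv:2311.04182.
6. M. Colombo, G. Crippa, M. Sorella, *Anomalous dissipation and lack of selection in the Obukhov–Corrsin theory of scalar turbulence*, Ann. PDE 9 (2023).
7. P. Constantin, A. Kiselev, L. Ryzhik, A. Zlatoš, *Diffusion and mixing in fluid flow*, Ann. of Math. 168 (2008).
8. P. Constantin, *An Eulerian–Lagrangian approach to the Navier–Stokes equations*, Comm. Math. Phys. 216 (2001).
9. C. De Lellis, L. Székelyhidi Jr., *Dissipative continuous Euler flows*, Invent. Math. 193 (2013).
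10. R. DiPerna, P.-L. Lions, *Ordinary differential equations, transport theory and Sobolev spaces*, Invent. Math. 98 (1989).
11. C. Doering, C. Foias, *Energy dissipation in body-forced turbulence*, J. Fluid Mech. 467 (2002).
12. T. Drivas, T. Elgindi, G. Iyer, I.-J. Jeong, *Anomalous dissipation in passive scalar transport*, Arch. Ration. Mech. Anal. 243 (2022).
13. T. Drivas, G. Eyink, *A Lagrangian fluctuation–dissipation relation for scalar turbulence. Part I*, J. Fluid Mech. 829 (2017).
14. T. Elgindi, K. Liss, *Norm growth, non-uniqueness, and anomalous dissipation in passive scalars*, Arch. Ration. Mech. Anal. 248 (2024).
15. T. Elgindi, K. Liss, J. Mattingly, *Optimal enhanced dissipation and mixing for a time-periodic, Lipschitz velocity field on $\mathbb T^2$*, arXiv:2304.05374.
16. C. Foias, R. Temam, *Structure of the set of stationary solutions of the Navier–Stokes equations*, Comm. Pure Appl. Math. 30 (1977).
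17. P. Isett, *A proof of Onsager's conjecture*, Ann. of Math. 188 (2018).
18. I.-J. Jeong, T. Yoneda, *Vortex stretching and enhanced dissipation for the incompressible 3D Navier–Stokes equations*, Math. Ann. 380 (2021).
19. C. J. P. Johansson, M. Sorella, *Anomalous dissipation via spontaneous stochasticity with a two-dimensional autonomous velocity field*, arXiv:2409.03599.
20. *Anomalous dissipation at Onsager-critical regularity*, arXiv:2512.24568.
21. *Stability of anomalous dissipation for the forced three-dimensional Navier–Stokes equations under geometric perturbations*, arXiv:2605.18126.
22. *An annular spiral construction for anomalous dissipation in the forced Navier–Stokes equations*, arXiv:2611.29458.
23. *Eddies that ride the flow: a model of turbulence with Richardson dispersion and anomalous dissipation*, arXiv:2611.07121.
24. *Richardson dispersion and anomalous dissipation for the random velocity model with controlled sweeping*, arXiv:2611.07694.
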